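\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,vmargin={3cm,3cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\A{{\mathbb A}}
\def\ve{\varepsilon}
\def\ov{\overline}
\def\1{{\mathbf 1}}
\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}
\def\Leb{\operatorname{Leb}}
\def\Cont{\operatorname{Cont}}
\def\noi{\noindent}

\title{Minkowski content and natural parametrization\\ of geodesics in Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every $\gamma\in(0,2)$, we prove that geodesics of the $\gamma$-Liouville quantum gravity metric have a Euclidean Minkowski content. If $\Delta$ is their dimension, then $\ve^{\Delta-2}$ times the area of the $\ve$-neighborhood of a geodesic segment converges almost surely to a positive and finite limit. This gives geodesics a natural parametrization as plane curves, and it applies to the conformally embedded Brownian map. We also show that the probability of passing within distance $\ve$ of a given point is asymptotic to a constant times $\ve^{2-\Delta}$. The proof does not require the value of $\Delta$, which is unknown. It relies on a renewal structure across scales for a geodesic that approaches a point.
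\end{abstract}

\section{Introduction}

This work concerns the size of geodesics in Liouville quantum gravity (LQG), a family of random metrics that includes the Brownian map. A classical way to measure a random fractal is to count its pieces at scale $\ve$ and renormalize. The approximation of Brownian local time by upcrossings is the prototype. Le Gall \cite{LG} proved a version for the Brownian map: after multiplication by $\ve^3$, the number of components of the complement of a ball that reach $\ve$ further from the center converges to a multiple of the density of the distance profile. His proof uses the special Markov property of the Brownian snake and an explicit first moment. We obtain a limit theorem of the same kind for geodesics, viewed as curves in the plane. Neither tool is available for this question, even in the Brownian case, and most of our work consists in building a substitute.

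Fix $\gamma\in(0,2)$. Let $h$ be a whole-plane Gaussian free field, and let $D$ be the associated $\gamma$-LQG metric on $\C$, constructed in \cite{DDDF,GM1}. Geodesics are parametrized by $D$-length, and $\dist$ denotes Euclidean distance. The $\Delta$-dimensional Minkowski content of a compact set $K$ is
$$\Cont(K):=\lim_{\ve\to0}\ve^{\Delta-2}\,\Leb\{z:\dist(z,K)\le\ve\},$$
when this limit exists.

\begin{theorem}\label{main}
There is a constant $\Delta=\Delta(\gamma)\in(1,2)$ such that the following holds a.s. For every geodesic $P:[0,T]\to\C$ and all $0<s<t<T$, the content $\Cont(P[s,t])$ exists and belongs to $(0,\infty)$. It is an additive and continuous function of the interval $[s,t]$, and $P[s,t]$ has Hausdorff and Minkowski dimension $\Delta$.

If $P$ is the geodesic between two fixed points, the values $s=0$ and $t=T$ are allowed. Moreover, the measures $\ve^{\Delta-2}\1_{\{\dist(z,P)\le\ve\}}\,\mathrm{d}z$ then converge weakly a.s.\ to a nonatomic measure $\mathfrak m$ with support $P$, and $\mathfrak m(P[s,t])=\Cont(P[s,t])$.
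\end{theorem}

Geodesics can thus be parametrized by their content. This parametrization is read off the curve alone, without reference to the field. Our second result gives the corresponding Green function.

\begin{theorem}\label{green}
Let $P$ be the geodesic between two fixed distinct points $a,b$. For every $z\notin\{a,b\}$, the limit
$$G(z):=\lim_{\ve\to0}\ve^{\Delta-2}\,\P(\dist(z,P)\le\ve)$$
exists and belongs to $(0,\infty)$. Furthermore, $\E[\mathfrak m(\mathrm{d}z)]=G(z)\,\mathrm{d}z$.
\end{theorem}

\noi{\bf Remark.} We do not compute $\Delta$, and we make no claim about the content near the endpoints of exceptional geodesics.

\medskip
Earlier results on this question are at the level of dimensions. Gwynne, Pfeffer and Sheffield \cite{GPS} proved that geodesics from a fixed point have a deterministic Hausdorff dimension, and Bhatia and Kavvadias \cite{BK2} obtained zero-one laws for geodesic segments. The dimension is smaller than $2$ by Miller and Qian \cite{MQ} and larger than $1$ by Fan and Goswami \cite{FG}. The strict inequalities $1<\Delta<2$ in Theorem \ref{main} come from these two papers. To our knowledge, the existence of the content was not known for any $\gamma$. Theorem \ref{main} is the analog for LQG geodesics of the theorem of Lawler and Rezaei \cite{LR} for SLE. Geodesics are not SLE curves \cite{MQ}, and no Loewner calculus is available for them. A different content, that of open sets with respect to $D$, was identified with the LQG area by Gwynne and Sung \cite{GS}.

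Let us describe the method. We construct a configuration of the field in an annulus that forces any geodesic visiting the inner disc to enter and leave through two given points. The outside then sees the inside only through one length. By smoothing the law of this length, we obtain an exact regeneration, which plays the part of the special Markov property. The difficulty is that regenerations must be found under the conditioning by a rare event whose exponent is unknown. We show that the configuration can be inserted at most scales without diverting the geodesic from its target. Hitting a small disc without regenerating is therefore exponentially less likely than hitting it, and a renewal equation gives exact asymptotics.

Several ideas are borrowed. The insertion argument is in the spirit of Kesten's pattern theorem \cite{Ke}, and its combination with a renewal equation is familiar from Ornstein--Zernike theory. The regeneration adapts the small sets and splitting technique of Markov chain theory \cite{Nu}. Steering geodesics with bump functions is a method of Gwynne and Miller \cite{GM1}, also used in \cite{BK1}. Coalescence points were used to decompose a geodesic around its starting point in \cite{BBG,GPS}. The second moment scheme follows \cite{GPeS,LR}. Finally, we rely on the strong confluence theorem of Bhatia and Kavvadias \cite{BK1}.

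Section \ref{sec-prelim} collects the facts that we use. Section \ref{sec-gates} constructs the regeneration, and Section \ref{sec-lemmas} shows that it occurs. In Section \ref{sec-conv} we prove Theorem \ref{green} and the existence of the content. Its positivity is established in Section \ref{sec-pos}, and Section \ref{sec-map} deals with the Brownian map.

\section{Preliminaries about the LQG metric}\label{sec-prelim}

\noi{\bf The metric.} We write $B(z,r)$ for an open Euclidean disc, $A[r,r']:=\{r\le|z|\le r'\}$, and $|Q|$ for the $D$-length of a path $Q$. A \emph{round set} is the plane, a closed disc or a closed annulus. For $K\subset\C$, we let $D_K(x,y)$ be the infimum of the lengths of paths from $x$ to $y$ in $K$. A minimizer is called a $K$-geodesic. The \emph{field in a closed set} $K$ means the intersection of the $\sigma$-fields generated by $h$ in the neighborhoods of $K$.

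We recall the following from \cite{DFGPS,GM1}. The metric $D$ is a length metric that induces the Euclidean topology, and its bounded sets are relatively compact. Lengths of paths in an open set are determined by the field in that set. Adding a continuous function $f$ to $h$ multiplies the length element by $e^{\xi f}$, where $\xi=\xi(\gamma)>0$. If an event is unaffected by adding constants to $h$, its probability is invariant under translations and dilations. All our events are of this type, once the normalizations specified below are taken into account.

By \cite[Lemma 3.20]{DFGPS}, $D_{\ov B(x,2|x-y|)}(x,y)$ is a.s.\ bounded by a positive power of $|x-y|$, for all sufficiently close $x,y$ in a given compact set. By chaining, $D_K$ is finite and continuous when $K$ is the closure of a bounded Lipschitz domain. Compactness and lower semicontinuity of length show that $K$-geodesics exist, and that $D_K$ is the increasing limit of the corresponding metrics for the neighborhoods of $K$. So $D_K$, and the lengths of paths in $K$, are determined by the field in $K$.

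The $K$-geodesic between two fixed disjoint compact sets is a.s.\ unique, by the argument of \cite[Theorem 1.2]{MQ}. Indeed, otherwise there is a rational disc such that one minimizer meets it and another misses its double. If we add $t$ times a nonnegative function supported in the double and positive on the disc, such a tie occurs for at most one $t$.

\medskip
\noi{\bf The free field.} We use the Markov property and three further facts.

\smallskip
(A) \emph{Absolute continuity.} A \emph{bump} is a smooth compactly supported function. Adding a fixed bump changes the law of $h$ into an equivalent one, with a density that has all moments. Whenever we choose a bump depending on the field, we take it from a fixed countable family. Thus almost sure properties hold for the modified field. Also, if with positive probability some bump brings the field into an event, then that event has positive probability. Next, let $U$ be an open disc or annulus, and fix the additive constant by a circle average outside $U$. Given the field outside $U$, the conditional law of the field in a compact subset of $U$ is equivalent to its unconditional law, and is quasi-invariant under adding constants.

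\smallskip
(B) \emph{Independence across scales.} Fix an annulus $A=A[r,r']$ and $\tau,\alpha,\beta>0$. There are $p<1$ and $C$ such that, if each event $E_j$ has probability at least $p$ and is determined by the field modulo constants in $e^{-j\tau}A$, then
$$\P(E_j\text{ fails for more than }\beta n\text{ indices }0\le j<n)\le Ce^{-\alpha n}.$$
This is \cite[Lemma 3.1]{GM2}, applied along arithmetic progressions of indices.

\smallskip
(C) \emph{Decoupling.} Let $\theta\in(0,1)$. Suppose that $X,Y\in[0,1]$ are determined by the field modulo constants, respectively in $\ov B(z,\theta r)$ and outside $B(z,r)$. Then
$$\E[XY]\le(\E[X]\,\E[Y])^{1/(1+\theta)}.$$
Indeed, as functions of the logarithm of the radius, the circle average has independent increments, and the other Fourier modes are independent Ornstein--Uhlenbeck processes with rates at least $1$. The two Gaussian spaces thus have correlation at most $\theta$, and Nelson's hypercontractive inequality \cite{Ne} applies.

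\medskip
\noi{\bf Confluence.} Proposition 6 of \cite{BK1} states the following. A.s., for every geodesic $P:[0,T]\to\C$, all $0<s<t<T$ and $\ve>0$, every geodesic whose endpoints are close enough to $P(s)$ and $P(t)$ contains $P[s+\ve,t-\ve]$. We record two immediate consequences.

\smallskip
(D) If geodesics $Q_n$ converge uniformly to $P$, and $0<t<T$, then $P(t)\in Q_n$ for large $n$.

(E) Every segment $P[s,t]$ with $0<s<t<T$ lies in a geodesic with rational endpoints.

\begin{lemma}\label{circle}
Fix $r>0$. A.s., for all $\sigma>0$ and every geodesic $S:[-\sigma,\sigma]\to\C$ with $|S(0)|=r$:
\begin{enumerate}
\item[\rm(i)] the function $t\mapsto|S(t)|$ does not have a local extremum at $0$;
\item[\rm(ii)] every geodesic on $[-\sigma,\sigma]$ that agrees with $S$ on $[-\sigma,0]$ agrees with $S$ near $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a geodesic with rational endpoints, the modulus has countably many local extreme values. The intersection of two such geodesics has countably many components that are not points. If (ii) fails, then (E) shows that $S(0)$ is an endpoint of such a component. By (E) again, a.s.\ only countably many radii violate (i) or (ii). We conclude by scale invariance and Fubini's theorem.
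\end{proof}

\section{Gates and regeneration}\label{sec-gates}

\begin{definition}
A closed annulus $Z$ is a \emph{gate} with \emph{posts} $p,q$ if these are interior points of $Z$, and every $Z$-geodesic with one endpoint on each boundary circle contains $p$ or $q$.
\end{definition}

Set $M:=A[1,7]$, $Z^+:=A[6,7]$ and $Z^-:=A[1,2]$. In this section, $h$ is normalized so that its average on $\{|z|=13/2\}$ is a constant $a_0$, to be chosen in Lemma \ref{minor}. Let $\mathcal P$ be the event on which:
\begin{enumerate}
\item[(a)] $Z^+$ is a gate with posts $p,q$ such that $D_{Z^+}(7,p)\le1$ and $D_{Z^+}(-7,q)\le1$;
\item[(a$'$)] $Z^-$ is a gate with posts $p',q'$ such that $D_{Z^-}(1,p')\le1$ and $D_{Z^-}(-1,q')\le1$;
\item[(b)] $D_M(\{1,7\},\{-1,-7\})\ge100$.
\end{enumerate}
We choose the posts of each gate as measurable functions of the field in that gate, and set
$$L:=D_M(p,p')+D_M(q,q'),\qquad \ell':=D_{\ov B(0,2)}(p',q'),\qquad\ell:=L+\ell'.$$

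\begin{lemma}\label{factor}
Suppose that $\mathcal P$ holds and $\ell\le20$. Let $\Omega\supset\ov B(0,9)$ be a round set, let $\Omega^\circ:=\Omega\setminus B(0,6)$, and let $x,y\in\Omega\setminus B(0,9)$. Then $D_\Omega(x,y)$ is the minimum of
$$D_{\Omega^\circ}(x,y),\qquad D_{\Omega^\circ}(x,p)+\ell+D_{\Omega^\circ}(q,y),\qquad D_{\Omega^\circ}(x,q)+\ell+D_{\Omega^\circ}(p,y).$$
The $\Omega$-geodesics from $x$ to $y$ that meet $\ov B(0,1)$ are exactly the concatenations of five shortest paths realizing one of the last two expressions, when that expression is minimal.
\end{lemma}

\begin{proof}
A geodesic is injective, and each of its crossings of $Z^+$ contains a post. So, if it enters $B(0,6)$, it crosses $Z^+$ exactly twice. It stays in $\ov B(0,7)$ between $p$ and $q$, and in $\Omega^\circ$ before and after. The part between $p$ and $q$ has length at most $\ell\le20$, whereas $D_M(\{p,p'\},\{q,q'\})\ge98$. This part must therefore enter $B(0,1)$. The same reasoning for $Z^-$ shows that it goes from $p$ to $p'$ in $M$, then to $q'$ in $\ov B(0,2)$, then to $q$ in $M$. Conversely, a concatenation of minimal length is a geodesic. It enters $B(0,1)$ because $\ell'<98$.
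\end{proof}

\begin{lemma}\label{minor}
For a suitable $a_0$, there is a function $\rho\in[0,1]$ of the field in $M$, vanishing outside $\mathcal P$ and with $\E[\rho]>0$, such that the following holds under $(\rho/\E[\rho])\cdot\P$. The field in $\{|z|\ge6\}$, the field in $\ov B(0,2)$ and $L$ are independent, and $L$ is uniform on $[5,20]$. The law of the field in $\ov B(0,2)$ is its law under $\P$ conditioned on an event determined by the field in $Z^-$.
\end{lemma}

\begin{proof}
Set $M^+:=A[3,7]$ and $M^-:=A[1,4]$. Let $E^+$ be the event on which:
\begin{itemize}
\item (a) holds;
\item $D_{M^+}(7,\frac72)$ and $D_{M^+}(-7,-\frac72)$ are at most $\frac14$;
\item every path of Euclidean diameter $\frac12$ in $M^+\cap\{|\Re z|\le\frac14\}$ has length at least $101$.
\end{itemize}
Define $E^-$ similarly with (a$'$), $M^-$ and the points $\pm1$ in place of $\pm7$. On $E:=E^+\cap E^-$, the event $\mathcal P$ holds with $101$ in place of $100$, and $L\le5$.

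\smallskip
\noi\emph{Step 1: $\P(E)>0$ for some $a_0$.} Start from a typical field. Let $C$ bound the internal diameters of the intersections of $Z^\pm$ and $M^\pm$ with each of the half-planes $\{\Re z\ge\frac12\}$ and $\{\Re z\le-\frac12\}$. Raise the field in $\{|\Re z|<\frac12\}$ so that paths of diameter $\frac12$ in $M\cap\{|\Re z|\le\frac14\}$ have length at least $1000\,C$.

We now turn $Z^+$ into a gate. Let
$$V:=A[6.3,6.7]\cap\{|\Re z|\le0.4\},\qquad V':=\{6.2<|z|<6.8,\ |\Re z|<0.5\},$$
and let $C'$ be the internal diameter of $Z^+\setminus V'$. Raise the field in $V'$ so that paths of diameter $0.01$ in $V$ have length greater than $C'$. Call the resulting field $\tilde h$. Let $\alpha_\pm$ and $\beta_\pm$ be the parts of the circles of radii $6.6$ and $6.4$ where $\pm\Re z\ge0.3$. Let $S_\pm$ be the unique $Z^+$-geodesic from $\alpha_\pm$ to $\beta_\pm$ for $\tilde h$. Pick $p\in S_+$ and $q\in S_-$ of modulus $6.5$. Finally, lower $\tilde h$ in the $1/k$-neighborhoods of the four arcs, in such a way that the $D_{Z^+}$-diameter of each neighborhood tends to $0$ as $k\to\infty$.

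For the last field, let $Q_k$ be a $Z^+$-geodesic between the two boundary circles. Then $|Q_k|\le C'$. Consider a subpath of $Q_k$ that crosses $A[6.3,6.7]$ within this annulus. It cannot move by $0.01$ in $V$ without meeting one of the four neighborhoods. For large $k$, it therefore avoids $\{|\Re z|\le\frac14\}$, so it stays on one side, say the right one. For the same reason, it meets the neighborhoods of both $\alpha_+$ and $\beta_+$.

A minimal portion joining these two neighborhoods has $\tilde h$-length at most $|S_+|+o(1)$, so it converges to $S_+$. Its short pieces near $p$ are geodesics for $\tilde h$. By (D), it contains $p$ for large $k$. Since the sequence $(Q_k)$ was arbitrary, $Z^+$ is a gate with posts $p,q$ for large $k$. Moreover, $D_{Z^+}(7,p)$ and $D_{Z^+}(-7,q)$ are at most $3C$.

We treat $Z^-$ in the same way, subtracting $5$ from all radii. Nothing has been lowered in $\{|\Re z|\le\frac14\}$. The conditions defining $E$ now hold if lengths are measured in any unit between $4C$ and $8C$, hence for some rational value of $a_0$. By (A), $\P(E)>0$ for some $a_0$.

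\smallskip
\noi\emph{Step 2: A product lower bound.} Let $\varphi\in[0,1]$ be a bump supported in $\{4<|z|<6\}$ and equal to $1$ on $A[4.5,5.5]$. We add two conditions to $E^+$: the Dirichlet product $(h,\varphi)_\nabla$ has absolute value at most $m$, and the distance across $A[4.5,5.5]$ is at least $20e^{-\xi m}$. For large $m$, the resulting event $E_m\subset E$ has positive probability.

Let $h^+,h^0,h^-$ be the fields in $Z^+$, $A[3,4]$ and $Z^-$. Given $h^0$, the fields in $M^+$ and $M^-$ are independent. By (A), the law of $(h^+,h^-)$ restricted to $E_m$ thus has a density of the form
$$(x,y)\longmapsto\E[k^+(x,h^0)\,k^-(y,h^0)]$$
with respect to the product of the laws of $h^+$ and $h^-$, where $k^\pm\ge0$. Replace $k^\pm$ by $k^\pm\wedge1$. We obtain a lower bound which is the inner product of $k^+(x,\cdot)$ and $k^-(y,\cdot)$ in a separable Hilbert space. Choose two vectors with positive inner product in the supports of their laws, and take small balls around them. The density is then bounded below on a product $\mathcal X\times\mathcal Y$ of sets of positive probability.

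\smallskip
\noi\emph{Step 3: Smoothing.} On $E_m$, the field $h+t\varphi$ satisfies $\mathcal P$ for all $t\in[0,m]$, with the same $h^\pm$. The function $t\mapsto L(h+t\varphi)$ increases from at most $5$ to at least $20$, and its logarithm is $\xi$-Lipschitz. The Cameron--Martin formula gives, for every $\Psi\ge0$,
\begin{align*}
\E[\1_{\mathcal P}\Psi(h^+,h^-,L)]&\ge c\int_0^m\E[\1_{E_m}\Psi(h^+,h^-,L(h+t\varphi))]\,\mathrm{d}t\\
&\ge c'\int_{\mathcal X}\P(h^+\in\mathrm{d}x)\int_{\mathcal Y}\P(h^-\in\mathrm{d}y)\int_5^{20}\Psi(x,y,l)\,\mathrm{d}l,
\end{align*}
with $c,c'>0$. The last measure thus has a density $\rho_1\le1$ with respect to the first. Take $\rho:=\1_{\mathcal P}\,\rho_1(h^+,h^-,L)$. Given the field in $M$, the fields outside and inside $M$ are independent, with laws that depend only on $h^+$ and $h^-$ respectively. The lemma follows.
\end{proof}

Fix $\tau\ge10$. The \emph{reference block} is $\A:=A[9e^{-\tau},9]$, and $\ov B(0,9e^{-\tau})$ is its \emph{inner disc}. Define the event $\mathcal I$ and the \emph{regeneration weight} $R$ by
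$$\mathcal I:=\{D_{A[9e^{-\tau},2]}(p',q')\le4\},\qquad R:=\rho\,\1_{\mathcal I}\,\1_{\{9\le\ell\le20\}}.$$
Choose $\rho_0\in(0,1)$ such that $\Pi_0:=\{\rho\ge\rho_0,\ 9\le L\le16\}$ has positive probability. The event $\Pi:=\Pi_0\cap\mathcal I$ is determined by the field in $\A$. Since $\ell'\le4$ on $\mathcal I$, we have
\begin{equation}\label{RPi}
R\ge\rho_0\1_\Pi.
\end{equation}
Let $\nu$ be the law of the field in $\ov B(0,2)$ described in Lemma \ref{minor}, further conditioned on $\mathcal I$. This event has positive probability, as one sees by lowering the field in $\{9e^{-\tau}<|z|<1\}$. For $t\ge0$, set
$$v(t):=\nu\big(\text{some }\ov B(0,2)\text{-geodesic from }p'\text{ to }q'\text{ meets }\ov B(0,9e^{-\tau-t})\big).$$

Let $U=B(z,r)$. An \emph{outer variable} for $U$ is a function of the field outside $U$ and of the distances $D_\Omega(x,y)$, for round sets $\Omega\supset\ov U$ and $x,y\in\Omega\setminus U$. We require it to be unaffected by adding constants to $h$.

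A \emph{hitting event} $H(\ve)$ for $U$ is the event that some $\Omega$-geodesic with prescribed endpoints in $\Omega\setminus U$ meets $\ov B(z,\ve)$. The endpoints may depend on the field outside $U$. We also allow the case where $\Omega=\ov U$ and the endpoints are arbitrary points of $\partial U$. This last event is denoted by $W(z,r,\ve)$, and it contains every other hitting event $H(\ve)$.

\begin{lemma}\label{regen}
For every hitting event $H$ and bounded outer variable $\Phi$ for $B(0,9)$, and every $t\ge0$,
$$\E[\Phi R\,\1_{H(9e^{-\tau-t})}]=v(t)\,\E[\Phi R\,\1_{H(1)}].$$
\end{lemma}

\begin{proof}
If $\ell'\le4$, the interval $[9,20]-\ell'$ is contained in $[5,20]$. Lemma \ref{minor} therefore shows that, under $(R/\E[R])\cdot\P$, the field in $\ov B(0,2)$ has law $\nu$ and is independent of the pair formed by $\ell$ and the field in $\{|z|\ge6\}$. By Lemma \ref{factor}, $\Phi$ and $H(1)$ are functions of this pair on $\{R>0\}$. On the same event, $H(9e^{-\tau-t})$ is the intersection of $H(1)$ with the event defining $v(t)$.
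\end{proof}

The block with center $z$ and radius $r$ is $z+A[re^{-\tau},r]$. We transfer all the preceding definitions to it by the map $x\mapsto z+rx/9$. Each block uses its own normalization of $h$.

\section{Preliminary lemmas}\label{sec-lemmas}

An annulus is \emph{$\Lambda$-regular} if it contains a loop around its center whose length is at most $\Lambda$ times the distance between its boundary circles. The probability of this event tends to $1$ as $\Lambda\to\infty$. We fix $\Lambda\ge1$ so large that this probability, for $A[\frac12,1]$, exceeds the threshold in (B) for $A=A[\frac14,2]$, step $1$, $\alpha=3$ and $\beta=\frac1{100}$. From now on, $\tau\ge1000\Lambda^2$.

Set $F:=\{e^{-\tau/2}<|z|<8\}$. The reference block is \emph{regular} if $F$ contains at least $120\Lambda^2$ disjoint $\Lambda$-regular annuli centered at $0$, and $A[9e^{-\tau},e^{-\tau/2}]$ contains one. Let $h'$ be obtained by resampling $h$ in $F$, given the field outside $F$. The next lemma is the main geometric step.

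\begin{lemma}\label{insert}
Let $\Pi'\subset\mathcal P\cap\{L\le16\}$ be an event of positive probability determined by the field in $M$. Fix a countable family of round sets containing $\ov B(0,9)$. There is a random variable $\mathbf c>0$, determined by the field in $\A$, such that the following holds a.s.

Suppose that $\A$ is regular and that $\Omega$ belongs to the family. Let $P$ be an $\Omega$-geodesic with endpoints outside $B(0,9)$ that meets the inner disc. Then, with conditional probability at least $\mathbf c$ given $h$, the field $h'$ satisfies $\Pi'\cap\mathcal I$ and has an $\Omega$-geodesic $P'$ with the same endpoints such that:
\begin{enumerate}
\item[\rm(i)] $P'$ contains a point of $P$ closest to the origin;
\item[\rm(ii)] $P'$ coincides with $P$ up to some point of $B(0,9)$, and then stays in $B(0,9)$ until it has run through an $M$-geodesic between $p$ and $p'$.
\end{enumerate}
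\end{lemma}

\begin{proof}
Here we fix the additive constant on the circle of radius $8.5$. Take the infimum of the conditional probability over all admissible $\Omega$ and $P$, with the value $1$ if there are none. Let $\mathbf c$ be its essential infimum given the field in $\A$.

Fix a typical value of the field in $\A$, and suppose that $\mathbf c=0$. There are then typical fields $h_n$ with this value in $\A$, sets $\Omega_n$, and admissible geodesics $P_n$ from $a_n$ to $b_n$, for which the conditional probability tends to $0$. We use the same resampled field in $F$ for all $n$, and call the results $h'_n$.

We will pass to a subsequence and show the following. With positive probability, there is a bump $f$ supported in $F\setminus M$ such that $h'_n+f$ satisfies the conclusion for all large $n$. A single $f$ and a single threshold for $n$ then work with positive probability. By the Cameron--Martin theorem, this contradicts the choice of $P_n$.

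\smallskip
\noi\emph{Step 1: The old geodesics.} Let $d_n$ be the internal metric of $\Omega_n$ for $h_n$. Set $O:=\{|z|\ge8\}$ and $I:=\ov B(0,e^{-\tau/2})$. Resampling does not change the lengths of paths in $O\cup I$. Let $u_1^n,u_2^n$ be the first and last points of $P_n$ on $\partial O$. Fix a time at which $P_n$ is closest to $0$. Let $u_3^n$ be its last point on $\partial I$ before that time, and $u_4^n$ its first point on $\partial I$ after it. Put
$$\alpha_n:=d_n(a_n,u_1^n),\quad\beta_n:=d_n(u_2^n,b_n),\quad\lambda_n:=d_n(u_1^n,u_2^n),\quad\lambda'_n:=d_n(u_3^n,u_4^n).$$

One of the regular annuli in $F$ has crossing distance at most $\lambda_n/(120\Lambda^2)$. Its loop meets $P_n$ before $u_3^n$ and after $u_4^n$, so $\lambda'_n\le\lambda_n/(120\Lambda)$. The loop of the regular annulus in $I$ has length $\lambda''\le\Lambda\lambda'_n$. Hence
\begin{equation}\label{sixty}
\lambda'_n+\lambda''\le\lambda_n/60.
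\end{equation}

Let $10\sigma$ be the smaller of the distances across the two annuli forming $\A\setminus F$. Paths of length at most $5\sigma$ that meet $\ov F$ stay inside the block. For such paths, being a $d_n$-geodesic does not depend on $n$, and we may apply (D) and Lemma \ref{circle} to them.

Along a subsequence, $u_i^n\to u_i$, $\lambda_n\to\lambda$ and $\lambda'_n\to\lambda'\ge20\sigma$. In particular, the four points $u_i$ are distinct. We may also assume that the piece of $P_n$ of length $2\sigma$ centered at $u_i^n$ converges to a geodesic $S_i:[-\sigma,\sigma]\to\C$.

\smallskip
\noi\emph{Step 2: The new field.} Let $\omega$ be the ratio between lengths for $h'$ and lengths for $h'$ normalized as in Section \ref{sec-gates}. By (A), with positive probability $h'$ satisfies $\Pi'$ and $\lambda/60\le\omega\le\lambda/30$. Fix such an $h'$. For this field, set $L_0:=D_M(7,1)+D_M(-7,-1)$. Then $L_0\le20\omega$, and \eqref{sixty} gives
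\begin{equation}\label{saving}
L_0+\lambda'\le21\omega<\lambda.
\end{equation}

Choose disjoint smooth arcs $\Gamma_1,\ldots,\Gamma_4$, with interiors in $F\setminus M$, that join $u_1,u_2,u_3,u_4$ to $7,-7,1,-1$ respectively. For large $k$, choose a bump $f_k$ supported in $F\setminus M$ with the following properties, where lengths refer to $h'+f_k$.
\begin{itemize}
\item We have $f_k\ge0$ outside the $1/k$-neighborhoods of the arcs.
\item The ends of each arc are joined within its $1/k$-neighborhood by a path of length at most $1/k$.
\item A path that starts in the union of $O$, $M$, $I$ and these four neighborhoods, and reaches Euclidean distance $1/k$ from this union, has length at least $k$.
\end{itemize}
To obtain the second property, use continuity of the metric near the ends of the arc, and lower the field along the remaining part of a path. The third is obtained by raising the field away from the union.

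It suffices to prove that $h'_n+f_k$ satisfies the conclusion when both $n$ and $k$ are large. So we let $n,k\to\infty$ along an arbitrary sequence, and we may extract further subsequences. Lengths for $h'_n+f_k$ are called new lengths.

We can go from $p'$ to $1$, along $\Gamma_3$, along $P_n$ to the loop in $I$, and along the loop. We then continue in the symmetric way to $q'$. This costs at most $2\omega+\lambda'+\lambda''+o(1)<4\omega$. So $\mathcal I$ holds.

\smallskip
\noi\emph{Step 3: The route of a new geodesic.} Let $Q$ be a new $\Omega_n$-geodesic from $a_n$ to $b_n$. Using the four arcs, we see that its new length satisfies
\begin{equation}\label{upper}
|Q|\le\alpha_n+L_0+\lambda'+\beta_n+o(1).
\end{equation}
Since $d_n(a_n,b_n)=\alpha_n+\lambda_n+\beta_n$, the path $Q$ must enter $F$. Its parts before the first and after the last visit to $\partial O$ have lengths at least $\alpha_n-C$ and $\beta_n-C$. The remaining part thus has bounded new length.

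Let $N_i$ be the closed $2/k$-neighborhood of $\Gamma_i$. A subpath of $Q$ that avoids the sets $N_i$, except possibly at its ends, stays within $1/k$ of one of $O$, $M$, $I$. We say that it is \emph{near} that set. Along it we have $f_k\ge0$. Uniformly over subpaths near $O$ or near $I$,
\begin{equation}\label{compare}
d_n(\text{ends of the subpath})\le\text{its new length}+o(1).
\end{equation}
To see this, set aside the initial and final parts of $Q$, whose lengths are unchanged. Cut the rest of the subpath into a bounded number of pieces of new length at most $\sigma$. The length of a piece that misses $F$ is unchanged. The other pieces stay in $\A$, and their subsequential limits are paths in $O\cup I$, where lengths for $h$ and $h'$ agree. Lower semicontinuity of length gives \eqref{compare}. Similarly, the new length of a subpath near $M$ is at least the $D_M$-distance between the limits of its ends, up to $o(1)$.

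Follow $Q$ until it meets some $N_i$, jump to its last visit to that set, and repeat. We obtain at most five subpaths linking $a_n$ to $b_n$ through distinct sets $N_i$. The first and last subpaths are near $O$. If all of them were near $O$, then \eqref{compare} would give $|Q|\ge\alpha_n+\lambda+\beta_n-o(1)$, contradicting \eqref{saving} and \eqref{upper}. So the first and last sets are $N_1$ and $N_2$. They come in this order, since the other order costs at least $\alpha_n+\beta_n+2\lambda-o(1)$.

The intermediate subpaths then have total length at most $21\omega+o(1)$. By (b), no subpath near $M$ joins $N_1\cup N_3$ to $N_2\cup N_4$. The route is therefore
$$a_n\xrightarrow{\ O\ }N_1\xrightarrow{\ M\ }N_3\xrightarrow{\ I\ }N_4\xrightarrow{\ M\ }N_2\xrightarrow{\ O\ }b_n.$$
The lower bounds for these five subpaths add up to the right side of \eqref{upper}, up to $o(1)$. Each of them is thus an equality up to $o(1)$, and the skipped parts of $Q$ have total new length $o(1)$.

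\smallskip
\noi\emph{Step 4: Exact merging.} Let $Q^*$ be the subpath near $I$, parametrized by new length. Its length is $\lambda'+o(1)$. By \eqref{compare} and the triangle inequality,
$$d_n(Q^*(s),Q^*(t))=|t-s|+o(1),$$
uniformly in $s,t$. Let $x_n$ be the point of $P_n$ at distance $\sigma$ before $u_3^n$. Since $d_n(x_n,u_4^n)=\sigma+\lambda'_n$, we also have $d_n(x_n,Q^*(t))=\sigma+t+o(1)$.

Along a subsequence, the restriction of $Q^*$ to $[0,\sigma]$ therefore converges to a path in $I$ that extends $S_3[-\sigma,0]$ as a geodesic. By Lemma \ref{circle}(ii), this path agrees with $S_3$ on some interval $[0,2\delta]$. By Lemma \ref{circle}(i), the point $y_3:=S_3(\delta)$ is interior to $I$. The field is unchanged around $y_3$, so short pieces of $Q^*$ near $y_3$ are geodesics for the old field. By (D), both $Q^*$ and $P_n$ eventually contain $y_3$.

The same argument at the other three ends gives common points $y_4,y_1,y_2$ of $Q$ and $P_n$. Each $y_i$ is within length $\sigma$ of $u_i^n$. The point $y_4$ is interior to $I$, and $y_1,y_2$ are interior to $O$.

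Consider the portions of $Q$ from $a_n$ to $y_1$, from $y_3$ to $y_4$, and from $y_2$ to $b_n$. They eventually avoid $\ov F$. Otherwise, short pieces of $Q$ centered at contact points would converge to a geodesic that touches $\partial I$ or $\partial O$ from one side at an interior time, contradicting Lemma \ref{circle}(i). These three portions thus have the same old and new lengths. So do the corresponding portions of $P_n$, which are old geodesics. Substituting the latter into $Q$ does not increase its new length, and gives a new geodesic $P'$.

Property (i) holds because the chosen closest point lies between $y_3$ and $y_4$. After $y_1$, the path $P'$ reaches $B(0,6)$ without leaving $B(0,9)$, by Step 3 and the choice of $\sigma$. Property (ii) then follows from Lemma \ref{factor}.
\end{proof}

Unless otherwise stated, we apply Lemma \ref{insert} to the family consisting of $\C$ and the discs $\ov B(0,9e^{j\tau})$, $j\ge0$. Given $\Pi'$ and $c_0>0$, a block is \emph{good} if it is regular and $\mathbf c\ge c_0$.

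\begin{lemma}\label{good}
For each $\Pi'$, one can choose $c_0>0$ and $C$ such that the following holds. Let $z\in\C$. For $0\le j<n$, consider the block with radius $e^{-j\tau}$ and a deterministic center $z_j$ such that $|z_j-z|\le e^{-(j+1)\tau}/9$. The probability that fewer than $n/2$ of these blocks are good is at most $Ce^{-3n\tau}$.
\end{lemma}

\begin{proof}
For integers $k\ge0$, consider the annuli $z_j+e^{-k}A[\frac12,1]$ contained in the $j$-th block. Each lies in $z+e^{-k}A[\frac14,2]$. By our choice of $\Lambda$, at most $(n\tau+1)/100$ of them fail to be $\Lambda$-regular, outside an event of probability $Ce^{-3n\tau}$. Each of the two regions in the definition of a regular block contains at least $\tau/3$ of these annuli. An irregular block thus contains at least $\tau/6$ irregular ones, so at most $n/10$ blocks are irregular.

Finally, $\P(\mathbf c\ge c_0)\to1$ as $c_0\to0$. We conclude by applying (B) with step $\tau$, $\alpha=3\tau$ and $\beta=\frac1{10}$.
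\end{proof}

We now define the exponent by
$$w(t):=\P(W(0,1,e^{-t})),\qquad\eta:=-\limsup_{t\to\infty}\frac{\log w(t)}t,\qquad\Delta:=2-\eta.$$
These quantities do not depend on $\tau$. The $\ve$-neighborhood of the geodesic from $0$ to $4$ covers an area at least $c\ve$ of $A[1,3]$. Hence $w(t)\ge ce^{-t}$, and $0\le\eta\le1$.

Let $R_j$ be the regeneration weight of the block with center $0$ and radius $e^{-j\tau}$. Set $\mathcal N_0:=1$ and
$$\mathcal N_n:=\1_{W(0,1,e^{-n\tau})}\prod_{j<n}(1-R_j).$$

\begin{proposition}\label{gap}
There is $\kappa\in(0,1)$ such that $\E[\mathcal N_n]\le Ce^{-(\eta+\kappa)n\tau}$.
\end{proposition}

\begin{proof}
Take $\Pi'=\Pi_0$ and write $W=W(0,1,e^{-n\tau})$. Let $F_j$ and $\Pi^{j}$ be the copies of $F$ and $\Pi$ in the $j$-th block, and let $\mathcal G_j$ be the event that this block is good. Let $\mathcal F_j$ be generated by the field outside $F_j$. For $j<n$, Lemma \ref{insert}(i) shows that $\P(\Pi^{j}\cap W\mid\mathcal F_j)\ge c_0$ on $\mathcal G_j\cap W$. Consequently,
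$$\P(\Pi^{j}\cap W\mid\mathcal F_j)\ge c_0\,\P(\mathcal G_j\cap W\mid\mathcal F_j).$$
The variable $X_j:=(1-\rho_0\1_{\Pi^{j}})(1+\rho_0c_0\1_{\mathcal G_j})$ thus satisfies $\E[X_j\1_W\mid\mathcal F_j]\le\P(W\mid\mathcal F_j)$. For $i\ne j$, the variable $X_i$ is $\mathcal F_j$-measurable. Removing the factors one at a time, we get $\E[\1_W\prod_{j<n}X_j]\le\P(W)$. By \eqref{RPi} and Lemma \ref{good},
$$\E[\mathcal N_n]\le(1+\rho_0c_0)^{-n/2}\,w(n\tau)+Ce^{-3n\tau}.$$
The result follows from the definition of $\eta$ and the bound $\eta\le1$.
\end{proof}

\section{Proof of Theorem \ref{green} and existence of the content}\label{sec-conv}

\noi{\bf The renewal equation.} Let $H$ be a hitting event and $\Phi$ a bounded outer variable for $B(0,1)$. For $t\ge0$, put $n=\lfloor t/\tau\rfloor$ and write
$$1=\prod_{i<n}(1-R_i)+\sum_{j<n}R_j\prod_{i<j}(1-R_i).$$
For $i<j$, the weight $R_i$ is an outer variable for $B(0,e^{-j\tau})$. Lemma \ref{regen} therefore gives
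\begin{equation}\label{decomp}
\E[\Phi\1_{H(e^{-t})}]=e(t)+\sum_{k=1}^{n}a_k\,v(t-k\tau),\qquad|a_k|\le\E[|\Phi|\mathcal N_{k-1}],\quad|e(t)|\le\E[|\Phi|\mathcal N_n].
\end{equation}
The coefficients $a_k$ do not depend on $t$. All terms are nonnegative when $\Phi\ge0$.

The function $v$ is itself of the form of the left side. Indeed, the density of $\nu$ is a bounded outer variable for $B(0,9e^{-\tau})$, and the event defining $v$ is a hitting event for this disc. By scaling and Proposition \ref{gap},
\begin{equation}\label{renewal}
v(t)=g(t)+\sum_{k=1}^{\lfloor t/\tau\rfloor}f_k\,v(t-k\tau),\qquad0\le f_k\le Ce^{-(\eta+\kappa)k\tau},\quad0\le g(t)\le Ce^{-(\eta+\kappa)t}.
\end{equation}

\begin{proposition}\label{asymp}
The function $\tilde v(t):=e^{\eta t}v(t)$ is bounded above and below by positive constants. There are $\delta>0$ and a positive integer multiple $T$ of $\tau$ such that $|\tilde v(t+T)-\tilde v(t)|\le Ce^{-\delta t}$. Moreover, $w(t)\le Ce^{-\eta t}$.
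\end{proposition}

\begin{proof}
We have $v\le Cw$. If $v$ decayed at an exponential rate larger than $\eta$, then so would $w$, by \eqref{decomp} and Proposition \ref{gap}. Hence $\limsup t^{-1}\log v(t)=-\eta$. Since $v$ is nonincreasing, it is everywhere positive, and for each $s\in[0,\tau)$ the series $V_s(x):=\sum_nv(s+n\tau)x^n$ has radius of convergence $x_0:=e^{\eta\tau}$.

Set $f(x):=\sum_kf_kx^k$ and $g_s(x):=\sum_ng(s+n\tau)x^n$. These functions are analytic and bounded, uniformly in $s$, on a disc of radius larger than $x_0$. By \eqref{renewal}, $(1-f)V_s=g_s$. As $g_s(0)=v(s)>0$, we have $f<1$ on $[0,x_0)$. If $f(x_0)<1$, then $V_s$ would extend to a larger disc. So $f(x_0)=1$.

Let $m$ be the greatest common divisor of $\{k:f_k>0\}$. The zeros of $1-f$ in $\{|x|\le x_0\}$ are the products of $x_0$ with the $m$-th roots of unity, and they are simple. By the residue theorem, $\tilde v(t)$ equals a bounded function of period $T:=m\tau$, up to an error $O(e^{-\delta t})$. This periodic function is not identically zero, because $x_0$ is a pole of $V_0$. Monotonicity of $v$ then gives the lower bound for $\tilde v$. The bound on $w$ follows from \eqref{decomp}.
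\end{proof}

Set $Y_t:=e^{\eta(t+T)}\1_{H(e^{-t-T})}-e^{\eta t}\1_{H(e^{-t})}$. Subtracting two instances of \eqref{decomp}, we obtain
\begin{equation}\label{diff}
|\E[\Phi Y_t]|\le C\sum_{0\le k\tau\le t+T}\E[|\Phi|\mathcal N_k]\;e^{\eta k\tau}\,e^{-\delta(t-k\tau)}.
\end{equation}
Everything above also applies with $\sqrt2\,\tau$ in place of $\tau$, with the same $\eta$. This gives a second period $T'$ such that $T'/T$ is irrational, which allows us to remove the periodicity.

\begin{lemma}\label{period}
Let $X_t\ge0$ be integrable random variables such that $e^{-\eta t}X_t$ is nonincreasing in $t$. Suppose that $\E|X_{t+T}-X_t|$ and $\E|X_{t+T'}-X_t|$ are at most $Ce^{-\delta t}$. Then $X_t$ converges a.s.\ and in $L^1$ to a limit $X_\infty$, and $\E|X_{nT}-X_\infty|\le C'e^{-\delta nT}$.
\end{lemma}

\begin{proof}
For each $s\ge0$, the sequence $X_{s+nT}$ converges a.s., and in $L^1$ at the stated rate. The limits for $s$ and $s+T'$ agree. So all the values $s=kT'$ give the same limit. Given $\zeta>0$, finitely many of these values form a $\zeta$-dense set modulo $T$. We conclude from the bound $X_{t'}\le e^{\eta(t'-t)}X_t$ for $t\le t'$.
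\end{proof}

\begin{proof}[Proof of Theorem \ref{green}]
Take a disc centered at $z$ whose closure avoids $a$ and $b$. By \eqref{diff} with $\Phi=1$ and Proposition \ref{gap}, Lemma \ref{period} applies to the function $e^{\eta t}\P(\dist(z,P)\le e^{-t})$. So $G(z)$ exists and is finite.

To prove positivity, identify the disc with $B(0,9)$ and consider a field with $R>0$. Join $a$ to $7$ and $b$ to $-7$ by disjoint arcs outside $B(0,7)$. As in Step 2 of Lemma \ref{insert}, add a bump supported outside $\ov B(0,7)$ that makes these connections very short, and that confines paths of length $30$ from $a$ to a small neighborhood of the arcs and of $\ov B(0,7)$. The weight $R$ is unchanged, and now $D(a,b)\le23$. By (b), the geodesic must meet $\ov B(0,1)$. Hence $\E[R\1_{H(1)}]>0$ by (A). Since $R\le1$, Lemma \ref{regen} and Proposition \ref{asymp} give $G(z)>0$.

The formula for $\E[\mathfrak m]$ is proved at the end of this section.
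\end{proof}

\noi{\bf Second moments.} Let $\Omega$ be $\C$ or $M$, and let $P$ be the $\Omega$-geodesic between fixed points $a,b$. The case $\Omega=M$ is needed in Section \ref{sec-pos}. Set
$$H_t(z):=\{\dist(z,P)\le e^{-t}\},\qquad d(z):=1\wedge\dist(z,\{a,b\}\cup\partial\Omega).$$
Proposition \ref{asymp} gives
\begin{equation}\label{onepoint}
e^{\eta t}\,\P(H_t(z))\le C\,d(z)^{-\eta}.
\end{equation}

\begin{lemma}\label{twopoint}
Let $\zeta>0$. For $z,z'$ in a bounded subset of $\Omega$, and $d:=d(z)\wedge d(z')$,
$$e^{2\eta t}\,\P(H_t(z)\cap H_t(z'))\le C\,d^{-2}\,e^{\zeta t}\,|z-z'|^{-\eta}.$$
\end{lemma}

\begin{proof}
Consider the annulus $A=z+A[r,r']$, with inner circle $\partial_-$. Let $\widehat W(z,r',r)$ be the event that
$$D_A(x,\partial_-)+D_A(y,\partial_-)\le D_A(x,y)$$
for some $x,y$ on the outer circle. This event contains $W(z,r',r)$ and is determined by the field in $A$. We claim that, for every $\zeta>0$,
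\begin{equation}\label{wired}
\P(\widehat W(0,1,e^{-s}))\le Ce^{-(\eta-\zeta)s}.
\end{equation}

By (B), there is $\Lambda'$ such that, outside an event of probability $Ce^{-s}$, the annulus $A_k:=e^{-k}A[\frac12,1]$ is $\Lambda'$-regular for some integer $k\in[(1-\zeta)s,s-3]$. Let $\psi\ge0$ be a bump supported in $A[\frac14,2]$, and equal on $A[\frac12,1]$ to a constant $m$ with $e^{-\xi m}(\Lambda'+2)<2$.

Suppose that $\widehat W(0,1,e^{-s})$ holds and that $A_k$ is $\Lambda'$-regular. Stop the shortest paths from $x$ and $y$ to $\partial_-$ when they reach the loop in $A_k$, and join them along the loop. Both original paths cross $A_k$. By the choice of $m$, the resulting path has length less than $D_A(x,y)$ for the field $h-\psi(e^k\cdot)$. A geodesic of the unit disc from $x$ to $y$ for this field must therefore meet $\ov B(0,2e^{-k})$. By (A) and H\"older's inequality, this has probability at most $Cw(k-1)^{1-\zeta}$. Summing over $k$ and changing $\zeta$ proves \eqref{wired}.

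Now let $\theta>0$ be small, and set $l:=|z-z'|\vee e^{-t}$ and $r:=\theta(|z-z'|\wedge d)/2$. The event $H_t(z)\cap H_t(z')$ implies the three events
$$W(z,r,e^{-t}),\qquad W(z',r,e^{-t}),\qquad\widehat W(z,d,2l/\theta),$$
where we omit an event if its radii are in the wrong order. The product of their probabilities is at most $Cd^{-2}e^{-2\eta t}l^{-\eta-\zeta}$. Two applications of (C) bound the probability of their intersection by the same quantity times $Ce^{4\theta t}$. Since $\zeta$ and $\theta$ are arbitrary, the lemma follows.
\end{proof}

Set $\mu_t(\mathrm{d}z):=e^{\eta t}\1_{H_t(z)}\,\mathrm{d}z$. Let $K$ be a compact set, contained in the interior of $M$ if $\Omega=M$.

\begin{proposition}\label{conv}
For each Borel set $S\subset K$, $\mu_t(S)$ converges a.s.\ and in $L^1$ to a limit $\mu_\infty(S)$. There is $\delta'>0$ such that $\E|\mu_{nT}(S)-\mu_\infty(S)|\le Ce^{-\delta'nT}$, uniformly in $S$.
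\end{proposition}

\begin{proof}
Put $Y_t(z):=e^{\eta(t+T)}\1_{H_{t+T}(z)}-e^{\eta t}\1_{H_t(z)}$, and let $\theta,\chi>0$ be small.

Suppose first that $|z-z'|$, $d(z)$ and $d(z')$ are at least $e^{-\chi t}$. Set $r:=\theta e^{-\chi t}/2$. By uniqueness of $P$, a point $x$ lies on $P$ if and only if $D_\Omega(a,x)+D_\Omega(x,b)=D_\Omega(a,b)$. So, for large $t$, $\Phi:=Y_t(z')$ is an outer variable for $B(z,r)$. It satisfies $|\Phi|\le Ce^{\eta t}\1_{W(z',r,e^{-t})}$. Let $\mathcal N_k$ now refer to the disc $B(z,r)$. By (C) and Propositions \ref{gap} and \ref{asymp}, for $k\tau\le t+T$,
$$\E[|\Phi|\mathcal N_k]\le Ce^{(3\theta+\chi)t}e^{-(\eta+\kappa)k\tau}.$$
We insert this bound into \eqref{diff}, rescaled to $B(z,r)$. Rescaling costs a factor $r^{-\eta-\delta}$. If $\theta$ and $\chi$ are small compared with $\kappa\wedge\delta$, we obtain
\begin{equation}\label{far}
|\E[Y_t(z)Y_t(z')]|\le Ce^{-(\kappa\wedge\delta)t/2}.
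\end{equation}

Let $S_t:=\{z\in S:d(z)\ge e^{-\chi t/4}\}$. We bound the second moment of $\int_{S_t}Y_t(z)\,\mathrm{d}z$. Pairs at distance at least $e^{-\chi t}$ are covered by \eqref{far}. By Lemma \ref{twopoint} with $\zeta=\chi/4$, the other pairs contribute at most
$$Ce^{\chi t/2}\,e^{\chi t/4}\,e^{-(2-\eta)\chi t}\le Ce^{-\chi t/4}.$$
By \eqref{onepoint}, the integral over $S\setminus S_t$ has $L^1$ norm at most $Ce^{-\chi t/4}$. Hence $\E|\mu_{t+T}(S)-\mu_t(S)|\le Ce^{-\delta't}$ for some $\delta'>0$. The same holds with $T'$, and Lemma \ref{period} applies.
\end{proof}

Take $\Omega=\C$. Applying Proposition \ref{conv} to all dyadic squares, we see that $\mu_t$ converges weakly a.s.\ to a finite measure $\mathfrak m$ carried by $P$. The $L^1$ convergence and \eqref{onepoint} give $\E[\mathfrak m(\mathrm{d}z)]=G(z)\,\mathrm{d}z$. This completes the proof of Theorem \ref{green}, and shows that $\mathfrak m(\{a,b\})=0$.

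\section{Positivity and proof of Theorem \ref{main}}\label{sec-pos}

Let $P$ be the geodesic between fixed points $a$ and $b$.

\begin{lemma}\label{energy}
A.s., $\mathfrak m$ has no atoms and gives no mass to sets of Hausdorff dimension less than $\Delta$. For every subarc $J$ of $P$, we have $\Cont(J)=\mathfrak m(J)$.
\end{lemma}

\begin{proof}
Fix a compact set that avoids $a$ and $b$. Let $S$ range over the dyadic squares of side $2^{-n}$ that meet it, and let $S^*$ be the concentric square of triple size. Then $\mathfrak m(S)\le\mu_\infty(S^*)$. Take $t_n=mnT$ with a large fixed integer $m$. For every $\zeta>0$ and large $n$, Proposition \ref{conv} and Lemma \ref{twopoint} give
$$\sum_S\E|\mu_\infty(S^*)-\mu_{t_n}(S^*)|\le C2^{-2n},\qquad\sum_S\E[\mu_{t_n}(S^*)^2]\le C2^{-(\Delta-\zeta)n}.$$
By the Borel--Cantelli lemma, $\sum_S\mathfrak m(S)^2\le2^{-(\Delta-2\zeta)n}$ for large $n$. So $\mathfrak m$ has finite energy of every order less than $\Delta$ on the compact set. This proves the first assertion.

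Since $P$ is a simple curve, the $\ve$-neighborhoods of $J$ and of $P\setminus J$ meet only near the endpoints of $J$ when $\ve$ is small. The second assertion then follows from weak convergence and the absence of atoms.
\end{proof}

Call an arc \emph{null} if its content exists and is zero. On $\mathcal P\cap\{L\le16\}$, the $M$-geodesic $P_M$ from $7$ to $1$ has length at most $18$, so it avoids $q$ and $q'$. It thus crosses each gate once, through $p$ and $p'$. Its portion between these points is the unique $M$-geodesic from $p$ to $p'$, and the rest of $P_M$ lies in $Z^+\cup Z^-$. Let $\Pi_1$ be the event that $\mathcal P$ holds, $L\le16$, and this portion is not null.

\begin{lemma}\label{nonnull}
We have $\P(\Pi_1)>0$.
\end{lemma}

\begin{proof}
Set $\Phi:=\1_{\mathcal P\cap\{L\le16\}}$. For $z\in A[3,4]$, this is an outer variable for every disc centered at $z$ of radius at most $\frac12$. Let $E$ be the event of the proof of Lemma \ref{minor}.

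The $e^{-n\tau}$-neighborhood of $P_M$ covers an area at least $ce^{-n\tau}$ of $A[3,4]$. By Lemma \ref{good}, the set of $z\in A[3,4]$ that are not the center of a regular block of radius $e^{-j\tau}$, for any $j\in[n/3,n)$, has expected area at most $Ce^{-3n\tau}$. Also, the internal diameter of $z+A[8r/9,r]$ tends to $0$ with $r$, uniformly over $z\in A[3,4]$.

By Fubini's theorem, there are $r=e^{-j\tau}<\frac12$ and a set of $z$ of positive area for which the following occurs with positive probability:
\begin{itemize}
\item the event $E$ holds;
\item the block with center $z$ and radius $r$ is regular, and $P_M$ meets its inner disc;
\item the annulus $z+A[8r/9,r]$ has internal diameter at most $1$.
\end{itemize}
On this event, resampling in the small block changes distances between points outside it by at most $1$. Since $E$ gives (b) with $101$, and $L\le5$, we still have $\Phi=1$ after resampling.

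Apply Lemma \ref{insert} to the small block, with $\Omega=M$ and $\Pi'=\Pi_0$. If $R$ is the regeneration weight of that block, we get $\E[\Phi R\,\1_{\{\dist(z,P_M)\le r/9\}}]>0$. By Lemma \ref{regen} and Proposition \ref{asymp},
$$\liminf_{t\to\infty}e^{\eta t}\,\E[\Phi\,\1_{\{\dist(z,P_M)\le e^{-t}\}}]>0.$$
Fatou's lemma and Proposition \ref{conv} for $P_M$ give $\E[\Phi\,\mu_\infty(A[3,4])]>0$, which proves the lemma.
\end{proof}

\begin{proposition}\label{positive}
A.s., $P$ has no null subarc other than single points.
\end{proposition}

\begin{proof}
For $\delta>0$, let $\sigma_1$ be the first time at which $P$ completes a null subarc of Euclidean diameter $\delta$. When this time exists, set
$$\sigma_2:=\sup\{t:P[\sigma_1,t]\text{ is null}\},\qquad Y:=P(\sigma_2).$$
Only finitely many maximal null arcs have diameter above any given positive value. So, if the proposition fails, there is a rational $\delta$ such that $\P(\sigma_1<\sigma_2)>0$. On this event, let $J$ be the image under $P$ of the middle third of $[\sigma_1,\sigma_2]$.

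A \emph{lattice block of level $j$} has radius $e^{-j\tau}$ and center in $\frac1{10}e^{-(j+1)\tau}\mathbb Z^2$. We define good blocks using $\Pi'=\Pi_1$. Apply Lemma \ref{good} to each lattice point $z$ of level $n-1$ in a bounded set, taking for $z_j$ the nearest lattice point of level $j$. There are $O(e^{2n\tau})$ such points $z$. So a.s., for large $n$, every point of $J$ lies in the inner disc of a good lattice block of level in $[n/3,n)$.

Let $Z_n$ be the number of good lattice blocks of these levels whose inner disc meets $J$, and whose full disc meets $P$ only at times in $(\sigma_1,\sigma_2)$. Since $P$ is simple, the second condition follows from the first for large $n$. Covering $J$ requires at least a constant times $e^{n\tau/3}$ inner discs. Hence $\E[Z_n]\ge ce^{n\tau/3}$ for large $n$.

Now resample a block counted by $Z_n$. By Lemma \ref{insert}(ii), with conditional probability at least $c_0$, the new geodesic follows $P$ up to a time in $(\sigma_1,\sigma_2)$. It then stays in the disc of the block until it has run through an arc that is not null. For the new field, $\sigma_1$ is unchanged and $Y$ belongs to this disc. Since resampling preserves the law of the field,
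$$c_0\,\E[Z_n]\le\sum_{\text{lattice blocks of level}<n}\P(Y\text{ belongs to the disc of the block})\le Cn.$$
The last bound holds because the discs of a given level have bounded overlap. This is a contradiction for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For fixed endpoints, Lemma \ref{energy} and Proposition \ref{positive} show that $\Cont(P[s,t])=\mathfrak m(P[s,t])$ is positive, finite, additive and continuous. A positive and finite content implies that the Minkowski dimension is $\Delta$. Lemma \ref{energy} gives the matching lower bound for the Hausdorff dimension. These statements hold simultaneously for all rational endpoints, and (E) extends them to the interior segments of all geodesics. Finally, $1<\Delta<2$ by \cite[Theorem 1.1]{FG} and \cite[Proposition 4.8]{MQ}.
\end{proof}

\section{Application to the Brownian map}\label{sec-map}

By \cite{MS} and \cite{GM1}, the Brownian map is isometric, up to a constant factor, to the unit area $\sqrt{8/3}$-LQG sphere with its LQG metric. Embed it conformally by sending three points sampled from the volume measure to $0$, $1$ and $\infty$.

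\begin{corollary}
A.s., the following holds in this embedding. Every interior segment of a geodesic of the Brownian map that avoids the three marked points has a positive and finite Minkowski content of dimension $\Delta(\sqrt{8/3})$. This content is additive and continuous along the geodesic.
\end{corollary}

\begin{proof}
On a disc with compact closure in $\C\setminus\{0,1\}$, the law of the field modulo constants is absolutely continuous with respect to that of $h$. This follows from the description of the sphere in \cite{AHS}. The conclusion of Theorem \ref{main}, for all sufficiently short geodesics in a smaller disc, is determined by this restriction of the field. It remains to cover the given segment by the interiors of finitely many short geodesics and to add their contributions.
\end{proof}

\end{document}
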